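# The Green–Griffiths–Lang conjecture for quasi-projective varieties with a big local system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the generalized Green–Griffiths–Lang conjecture for every smooth quasi-projective variety carrying a big complex local system, with no condition on the monodromy group. When such a variety is of log general type, we also bound the degree of curves outside a proper closed subset linearly by their Euler characteristic.

## 1. Introduction

Unless stated otherwise, varieties are complex, irreducible, and locally closed in a fixed projective space. The logarithmic Kodaira dimension $\bar\kappa$ is computed on a resolution.

A representation $\rho:\pi_1(X)\to \mathrm{GL}_N(\mathbb C)$ is *large* if it has infinite monodromy on the normalization of every positive-dimensional closed subvariety. It is *big* if this holds for the subvarieties not contained in some fixed countable union of proper closed subsets.

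Following [CDY], the four *special sets* are the Zariski closures of the following unions:

- $\mathrm{Sp}_{alg}(X)$: positive-dimensional closed subvarieties that are not of log general type;
- $\mathrm{Sp}_{sab}(X)$: images of non-constant morphisms $A^\circ\to X$, where $A^\circ$ is open in a semi-abelian variety and has complement of codimension $\ge2$;
- $\mathrm{Sp}_h(X)$: entire curves;
- $\mathrm{Sp}_p(X)$: images of holomorphic maps from the punctured disc $\mathbb D^*$ with an essential singularity at $0$.

For a morphism $f:C\to X$ from a smooth curve, $\deg f$ is the degree of the pull-back of $\mathcal O(1)$ to the completion of $C$. We say that $X$ is *algebraically hyperbolic modulo $Z$* if there is $c>0$ such that $\deg f\le -c\,\chi(C)$ for all non-constant $f$ with $f(C)\not\subset Z$. Here $\chi$ is the topological Euler characteristic.

### Previous results

- Brunebarbe [Br1] treated **projective** $X$. For big $\rho$, he showed that $X$ is of general type if and only if any one of the first three special sets is proper. For large $\rho$, these three sets coincide.
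- Cadorel, Deng and Yamanoi [CDY, Theorems C, D] proved the corresponding statements for all four sets on smooth quasi-projective $X$, provided $\rho$ is **reductive**.
- Deng and Yamanoi [DY] treated coefficient fields of positive characteristic.

See [De] for a survey. The quasi-projective case with arbitrary complex monodromy is stated as open in [Br1]. We settle it.

### New results

**Theorem A.** *Let $X$ be a smooth quasi-projective variety with a big representation $\pi_1(X)\to\mathrm{GL}_N(\mathbb C)$. The following are equivalent.*

1. *$X$ is of log general type.*
2. *$\mathrm{Sp}_{alg}(X)\ne X$.*
3. *$\mathrm{Sp}_{sab}(X)\ne X$.*
4. *$\mathrm{Sp}_h(X)\ne X$.*
5. *$\mathrm{Sp}_p(X)\ne X$.*
6. *$X$ is algebraically hyperbolic modulo a proper closed subset.*

**Theorem B.** *Let $X$ be quasi-projective, possibly singular or reducible, with a large complex local system. Then the four special sets are equal to a single set $\mathrm{Sp}(X)$, and $X$ is algebraically hyperbolic modulo $\mathrm{Sp}(X)$. Moreover, $\mathrm{Sp}(X)\neq X$ if and only if some component of $X$ is of log general type.*

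To my knowledge, (1)⇒(5) for non-reductive $\rho$ and (1)⇒(6) are new even for projective $X$. Both follow from a relative statement.

**Theorem C.** *Let $\psi:X\to B$ be a dominant morphism of smooth varieties whose geometric generic fibre is irreducible and of log general type. Assume that $X$ has a big complex representation, or that this fibre has maximal quasi-Albanese dimension. Then there are a closed $Z\subsetneq X$ and $c>0$ such that:*

*(i) if $f:\mathbb D^*\to X$ is holomorphic, $f(\mathbb D^*)\not\subset Z$, and $\psi f$ has no essential singularity, then $f$ has none;*

*(ii) every morphism $f:C\to X$ from a smooth curve with $f(C)\not\subset Z$ satisfies*
$$\deg f\le c\,(|\chi(C)|+1+\deg \psi f).$$

When $B$ is a curve, (ii) is a Lang–Vojta height inequality for algebraic points, with an ineffective constant. For earlier results related to the second case of Theorem C, see [Y2, Br2, XY, Ga1, Ga2].

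### Method

A sequence of counterexamples defines a point of $X$ over an ultraproduct, as in the theory of globally valued fields of Ben Yaacov and Hrushovski. We study its Zariski closure over the differential field of small functions. Hodge theory reduces the problem to torus bundles over abelian varieties. These are not groups, and their bases need not be constant, so the second main theorem of [NWY] does not apply. Our substitute is Proposition 5.1.

## 2. Quoted results

A *model* of a smooth variety is a smooth proper birational modification of a connected finite étale cover.

**(Q1)** [CDY, Theorem A, Corollary B]. A Zariski dense representation into a semisimple group is, on some model $X'$, pulled back along a dominant morphism $X'\to Y$ from a big Zariski dense representation on a smooth variety $Y$. Any such $Y$ is of log general type, and $\mathrm{Sp}_p(Y)\neq Y$.

**(Q2)** [CDY, proofs of Theorems A and I]. Let $Y$ be smooth, with a big Zariski dense representation into an almost simple group. After passing to a model, with normal crossing compactification $(\bar Y,D)$, one of the following holds.

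- (a) $Y$ carries a polarized integral variation of Hodge structure with generically immersive period map.
- (b) $Y$ has a big, Zariski dense, unbounded $p$-adic representation. Its spectral cover $\nu:\bar Y'\to\bar Y$ is finite, with $\bar Y'$ normal. Over $Y$, it is étale outside the zero loci of finitely many nonzero sections $\eta$ of $\nu^*\Omega^1_{\bar Y}(\log D)$. A resolution of $\nu^{-1}(Y)$ has maximal quasi-Albanese dimension.

We use (Q2) only for the degree inequalities.

**(Q3)** [CDY, Theorem J]. If a smooth $X$ has maximal quasi-Albanese dimension and is not of log general type, then $\mathrm{Sp}_{sab}(X)=X$.

**(Q4)** [BBT, Theorem 1.3]. Every complex local system on a normal variety has an algebraic Shafarevich morphism, contracting exactly the subvarieties with finite monodromy. Hence, for a big local system, the positive-dimensional such subvarieties lie in a proper closed subset.

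**(Q5)** [KP, §9], with Stein factorization. If $X\to Y$ is dominant and the components of a very general fibre are of log general type, then $\bar\kappa(X)\ge\dim X-\dim Y+\bar\kappa(Y)$.

**(Q6)** [BW, Ara]. For smooth $W$, the characters $\theta$ with $H^1(W,\mathbb C_\theta)\ne0$ form a finite union of torsion translates of subtori. If this set contains a positive-dimensional subtorus, then $W$ has a dominant morphism to a curve with $\chi<0$.

**(Q7)** [Ha]. The Malcev Lie algebra of a smooth pointed variety has a functorial mixed Hodge structure. It is compatible with the bracket and with the mixed Hodge structure on $H_1$.

We also use a standard consequence of easy addition and the countability of the components of the Hilbert scheme.

**(Q8)** Suppose the components of a very general fibre of a dominant morphism $X\to B$ are of log general type. Then so is every closed subvariety of a fibre passing through a very general point of $X$.

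## 3. The field of small functions

### 3.1. Places

Fix a non-principal ultrafilter on $\mathbb N$. Fix also an ultrafilter on $(2,\infty)$ containing the complement of every set of finite measure. Limits in $i$ and $r$ are taken along these.

Consider a sequence of connected Riemann surfaces $S_i$, each with a nonzero meromorphic vector field $\partial$, in one of two settings.

*Algebraic setting.* The $S_i$ are compact, and numbers $\tau_i>0$ are given. The places are the points $v\in S_i$. They are called finite, have mass $1$, and $v(g)=\mathrm{ord}_v g$.

*Analytic setting.* The map $z:S_i\to\{|z|>1/2\}$ is a finite branched cover and $\partial=d/dz$. Functions $\tau_i(r)$ are given with $\tau_i(r)/\log r\to\infty$. For each $r$ there are two kinds of places.

- The finite places are the points with $1<|z|<r$. They have mass $\log(r/|z|)$, and $v(g)=\mathrm{ord}_v g$.
- The infinite places are the points with $|z|=r$. They carry the measure $d\arg z/2\pi$, and $v(g)=-\log|g(v)|$.

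A function on places, or a set of places, means a family of measurable ones indexed by $i$, respectively by $(i,r)$. For $u\geq0$ put
$$\int u=\lim_i\frac1{\tau_i}\int u_i,\qquad\text{respectively}\qquad \int u=\lim_i\lim_r\frac1{\tau_i(r)}\int u_{i,r}.$$
Write $u^\pm=\max(\pm u,0)$. We write $u\lesssim u'$ on $\Sigma$ if $\int_\Sigma(u-u')^+=0$, and $u\approx u'$ if this holds in both directions. A set $\Sigma$ is *thin* if $\int_\Sigma1=0$.

We always assume that, on the finite places,
$$\int|\mathrm{ord}_v\partial|=0.\tag{3.1}$$
Then the infinite places, together with the zeros and poles of $\partial$, form a thin set $\Sigma_0$.

For $g$ in the ultraproduct of the fields of meromorphic functions on the $S_i$, put $h(g)=\int v(g)^-$. Jensen's formula holds with error $O(\log r)$. So in both settings we have the product formula
$$\int v(g)^+=\int v(g)^-\qquad(g\ne0).$$
Also $v(g+g')\gtrsim\min(v(g),v(g'))$. Therefore
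$$M=\{g:h(g)<\infty\},\qquad K=\{g:h(g)=0\}$$
are fields, and $v(a)\approx0$ for $a\in K^\times$. The field of constants $K_0=\ker\partial$ is an ultrapower of $\mathbb C$. It is algebraically closed and lies in $K$.

Call $g\in M$ *bounded on $\Sigma$* if $v(g)\gtrsim0$ on $\Sigma$. In that case $v(g)\ge0$ on $\Sigma$ off a thin set. The elements bounded on $\Sigma$ form a $K$-algebra that is integrally closed in $M$. In particular, $K$ is algebraically closed in $M$.

The main analytic input is:
$$\partial g/g\ \text{ is bounded on every thin set, for all } g\in M^\times.\tag{3.2}$$
At finite places this follows from $v(\partial g/g)\ge-1-|\mathrm{ord}_v\partial|$. At infinite places it is the lemma on the logarithmic derivative: $m(r,\partial g/g)=O(\log^+T(r,g)+\log r)$ outside a set of finite measure. See [Y3] for Nevanlinna theory on such covers.

It follows that $\partial M\subset M$, and that $v(\partial^jg)\gtrsim v(g)$ on thin sets. Off $\Sigma_0$, differentiation creates no new poles. Hence $\partial$ preserves boundedness on any set, and in particular $\partial K\subset K$.

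### 3.2. Points

Let $V$ be a quasi-projective $K$-variety and $x\in V(M)$. We say that $x$ is *bounded on $\Sigma$* if there are a finite partition $\Sigma=\bigsqcup\Sigma_a$ and affine open sets $U_a\ni x$ such that $\varphi(x)$ is bounded on $\Sigma_a$ for all $\varphi\in\mathcal O(U_a)$. The point $x$ is:

- *bounded* if it is bounded on the set of all places;
- *integral* if it is bounded off a thin set;
- *generic* if it lies in no proper closed $K$-subset.

The charts may be refined at will. Indeed, if $\sum\varphi_j\varphi_j'=1$ on a chart, partition the places according to which $v(\varphi_j(x))$ is smallest. The same device shows that all points of projective varieties are bounded.

Boundedness on $\Sigma$ is therefore preserved by morphisms, by fibre products, and by lifting along projective morphisms. A global regular function takes a value in $K$ at a bounded point.

Let $Z$ be a closed subscheme not containing $x$, with ideal generated by $\varphi_j$ on $U_a$. Put
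$$\lambda_Z(x)=\min_jv(\varphi_j(x))^+\quad\text{on }\Sigma_a.$$
Up to $\approx$, this local Weil function is independent of choices, functorial, monotone in $Z$, and additive for products of ideals. If $\lambda_Z(x)\approx0$ on $\Sigma$, then $x$ is bounded in $V\setminus Z$ on $\Sigma$.

Weil's construction likewise gives additive, functorial heights $h_L$ on projective $K$-varieties. There are no error terms, because $v(a)\approx 0$ for $a\in K^\times$.

### 3.3. Extensions

Let $V'\to V$ be finite étale and let $x\in V(M)$ be integral. A lift of $x$ is defined on connected covers $S_i'\to S_i$ of a fixed degree $d$.

Locally on $V$, the cover is given by a monic polynomial with invertible discriminant. So the covers $S_i'\to S_i$ ramify only over a thin set, and (3.1) holds on $S_i'$.

Replace $S_i,\tau_i$ by $S_i',d\tau_i$. This preserves the integrals of functions pulled back from $S_i$. Taking characteristic polynomials shows that the new field $K$ is algebraic over the old one. Thus generic points remain generic, and the lift of $x$ is integral.

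In particular, taking $V=\operatorname{Spec}K$, we may assume that any finitely many objects over $\bar K$ are defined over $K$. We do so without comment.

### 3.4. Approximation on thin sets

The next proof is Steinmetz's Wronskian argument [St].

**Lemma 3.1.** *Let $g\in M\setminus K$, let $a_1,\dots,a_n\in K$ be distinct, and let $\Sigma$ be thin. Then*
$$\sum_j\int_\Sigma v(g-a_j)^+\le2h(g).$$

*Proof.* Let $T_s$ be the $K_0$-span of the monomials of degree $\le s$ in the $a_j$. Put $p=\dim T_s$ and $p'=\dim T_{s+1}$. Let $\Delta$ be the Wronskian of a basis of $T_{s+1}$ followed by $g$ times a basis of $T_s$. It is nonzero because $g\notin K$. It is unchanged when $g$ is replaced by $g-a_j$.

Enlarge $\Sigma$ to contain $\Sigma_0$ and the poles of the basis elements. On $\Sigma$, (3.2) and $v(a_j-a_l)\approx0$ give
$$v(\Delta)\gtrsim p\max_jv(g-a_j)\gtrsim p\sum_jv(g-a_j)^+-p\,v(g)^-.$$
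Off $\Sigma$ we have $v(\Delta)\ge-(p+p')v(g)^-$. Indeed, at a pole of $g$, the function $g^{-p-p'}\Delta$ is a Wronskian of regular functions.

The product formula now bounds the sum by $(1+p'/p)h(g)$. Since $\dim T_s$ grows polynomially, $\inf_s p'/p=1$. ∎

We combine this with Siegel's division trick.

**Lemma 3.2.** *Let $x$ be a generic $M$-point of an abelian variety $A\neq0$ over $K$. Then $\lambda_0(x)\approx0$ on every thin set $\Sigma$.*

*Proof.* Let $L$ be symmetric and very ample. By §3.3 we may assume that $x=nx_n$ and that $A[n]$ is rational. Choose a non-constant ratio $\varphi$ of two sections of $L$ that is regular and injective on $A[n]$. Then $\varphi(x_n)\notin K$, and
$$\lambda_0(x)\approx\sum_{a\in A[n]}\lambda_a(x_n)\lesssim\sum_{a\in A[n]}v(\varphi(x_n)-\varphi(a))^+.$$
Lemma 3.1 gives $\int_\Sigma\lambda_0(x)\le2h_L(x_n)=2h_L(x)/n^2$. Let $n\to\infty$. ∎

## 4. Varieties with a derivation

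A *derivation on $V$* means a derivation $\delta$ of $\mathcal O_V$ extending $\partial|_K$. A point $q$ is a *solution* if $\partial(\varphi(q))=(\delta\varphi)(q)$ for all local functions $\varphi$. A closed set is *invariant* if its ideal is $\delta$-stable.

In characteristic zero, the radical and the minimal primes of a $\delta$-stable ideal are $\delta$-stable. So intersections and components of invariant sets are invariant. The closure of a solution is invariant.

The codimension-two part of the next lemma adapts an argument of Yamanoi; see [NWY].

**Lemma 4.1.** *Let $q\in V(M)$ be a generic integral solution. Let $Z\subsetneq V$ be closed, and either invariant or of codimension $\ge2$. Then $q$ is integral in $V\setminus Z$.*

*Proof.* Work on an affine chart with coordinates $x_1,\dots,x_n$, and on a set of places where $q$ is bounded in this chart. We must show that the subset $\Sigma$ where $\lambda_Z(q)>0$ is thin.

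Suppose $Z$ is invariant. At a place of $\Sigma$ off a thin set, take a generator $\varphi$ of $I_Z$ for which $\varphi(q)$ has least order $m>0$. Its derivative has order $m-1$. But $\delta\varphi\in I_Z$, so the derivative has order $\ge m$. Hence there is no such place.

Suppose $\dim Z\le d-2$, where $d=\dim V$. Fix an integer $\ell\ge1$. The polynomials of degree $\le m$ in the $x_j$ span a space of functions of dimension $\gg m^d$. Impose successively the conditions
$$\delta^j\varphi|_Z=0,\qquad 0\le j<\ell m.$$
Each is $K$-linear on the subspace defined by the previous ones. Since $\delta^j\varphi$ has degree $O_\ell(m)$, each has rank $O_\ell(m^{d-2})$. The total rank is $O_\ell(m^{d-1})$, so for large $m$ some $\varphi\ne0$ satisfies all the conditions.

Then $\varphi(q)\neq0$, and $v(\varphi(q))\ge\ell m$ on $\Sigma$ off a thin set. Hence
$$\ell m\int_\Sigma1\le h(\varphi(q))\le m\sum_j h(x_j(q)).$$
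As $\ell$ is arbitrary, $\Sigma$ is thin. ∎

Let $A$ be an abelian variety. A subspace $N\subset H^1(A,\mathcal O)=\mathrm{Ext}(A,\mathbb G_a)$ defines a commutative extension $\pi:G_N\to A$ by the vector group $N^\vee$. We have
$$\mathcal O(G_N)=K,\qquad H^1(G_N,\mathcal O)=H^1(A,\mathcal O)/N.\tag{4.1}$$
Indeed, filter $\pi_*\mathcal O$ by degree. The first page of the resulting spectral sequence is the Koszul complex $\mathrm{Sym}^\bullet N\otimes\bigwedge^\bullet H^1(A,\mathcal O)$. Conversely, every vector extension of $A$ without non-constant regular functions is some $G_N$.

The next lemma uses ideas of Buium [Bu], Pillay–Ziegler [PZ] and Kolchin. A *coset* is a translate of a connected algebraic subgroup, over $\bar K$.

**Lemma 4.2.** *Let $\delta$ be a derivation on $G=G_N$. Let $y\in G(M)$ be a solution such that $\pi(y)$ lies in no proper coset of $A$. Then every irreducible invariant $Z\subsetneq G_{\bar K}$ maps into a proper coset of $A$. In particular, $y$ is generic.*

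*Proof.* The argument is purely algebraic. Replace $K$ and $M$ by their algebraic closures; the constants remain $K_0$. Suppose that $\pi(Z)$ lies in no proper coset.

By (4.1), all global vector fields on $G$ belong to $\mathfrak g=\operatorname{Lie}G$. So $[\delta,\cdot]$ acts on $\mathfrak g$. It preserves $\{\xi:\xi I_Z\subset I_Z\}$, which is the Lie algebra of the connected stabilizer $S$ of $Z$. Hence $\delta$ descends to $G/S$. The hypotheses pass to this quotient, so we may assume that the stabilizer $\Phi$ of $Z$ is finite.

*Step 1: $A$ is defined over $K_0$.* Let $\mathcal D_m=\mathrm{Sym}^{\le m}\mathfrak g$ be the space of translation-invariant differential operators of order $\le m$. It is a differential module under $[\delta,\cdot]$. The subspace
$$E_m=\{P\in\mathcal D_m\otimes K(Z):(P\varphi)|_Z=0\text{ for all }\varphi\in I_Z\}$$
is stable under the derivation, because $I_Z$ is.

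At a geometric generic point $z$ of $Z$, the spaces $E_m$ determine the formal germ of $Z-z$ at $0$. So they determine $Z-z$, and hence $z$ modulo $\Phi$. Therefore, for large $m$, the Plücker point of $E_m$ generates a field containing $K(Z/\Phi)$.

Let $Y$ be the projective $K$-closure of this Plücker point. We obtain a rational map $Y\dashrightarrow A/\pi(\Phi)$ whose image lies in no proper coset.

The Plücker line is stable under the derivation, so the homogeneous ideal of $Y$ is stable too. Over the algebraic closure $K_1$ of a Picard–Vessiot extension for $\mathcal D_m$, this ideal is spanned by horizontal elements. Thus $Y_{K_1}$ is defined over $K_0$, and so is the Albanese variety of its resolution. Now $A_{K_1}$ is a quotient of that Albanese variety. By Chow's rigidity theorem for abelian varieties, $A\simeq A_0\otimes_{K_0}K$.

*Step 2: $G$ is defined over $K_0$.* Let $\delta_0=1\otimes\partial$ on $A$. The difference $\delta\pi^*-\pi^*\delta_0$ is a global section of $\pi^*T_A$, hence an element of $\operatorname{Lie}A$. So $\delta$ preserves $\mathcal O_A$.

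Since $\operatorname{Lie}A$ acts trivially on $H^1(A,\mathcal O)$, the derivation $\delta$ acts there as $1\otimes\partial$. It preserves the kernel $N$ of the map to $H^1(G,\mathcal O)$. Thus $N$ is defined over $K_0$. It follows that $G=G_0\otimes K$ and $\delta=\delta_0+\xi$, where $\delta_0=1\otimes\partial$ and $\xi\in\mathfrak g$.

*Step 3: the contradiction.* Let $Z_0\subset Z$ be a minimal nonempty invariant closed set. It is irreducible. Translations by $G_0(K_0)$ commute with $\delta$, so each such translate of $Z_0$ is equal to $Z_0$ or disjoint from it.

The closure $H$ of $Z_0-Z_0$ is $\delta_0$-invariant, hence defined over $K_0$. The $K_0$-points of $Z_0-Z_0$ are dense in $H$, and they stabilize $Z_0$. So $H$ is a proper subgroup and $Z_0=z_0+H$.

In $G/H$, the images of $y$ and $z_0$ are both solutions. Their difference is a solution for $\delta_0$, that is, a $K_0$-point. Thus $y$ lies in a coset of $H$. Finally $\pi(H)\neq A$, since otherwise $G/H$ would be a nontrivial affine quotient of $G$. This contradicts the hypothesis on $y$. ∎

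## 5. Torus bundles over abelian varieties

A *torus bundle* $P\to A$ is a fibre product of $r\ge0$ $\mathbb G_m$-torsors over an abelian variety. A morphism $\alpha:W\to P$ is *nondegenerate* if, over $\bar K$:

- the image of $W$ in $A$ lies in no proper coset; and
- no non-constant unit on $P$ is constant on $\alpha(W)$.

Quasi-Albanese maps are nondegenerate. From now on, "generically finite" means generically finite onto the image.

**Proposition 5.1.** *Let $W$ be a smooth geometrically irreducible $K$-variety with a generic integral point $w\in W(M)$. Then every nondegenerate $\alpha:W\to P$ is dominant. If $\alpha$ is also generically finite, then $\bar\kappa(W)\le0$.*

*Proof.* Put $p=\alpha(w)$, and let $x$ be its image in $A$.

**Step 1: a differential equation for $p$.** Let $N\subset H^1(A,\mathcal O)$ consist of the classes of those $\mathbb G_a$-torsors to which $x$ has a bounded lift. Taking fibre products shows that $N$ is a subspace, and that $x$ has a bounded lift $y$ to $G=G_N$. We claim:

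$(*)$ *Every bounded lift of $y$ to a $\mathbb G_a^n$-torsor over $G$ lies on a global section.*

It suffices to treat $n=1$. By (4.1) the torsor comes from $A$. Its class lies in $N$ by the definition of $N$, so the torsor is trivial on $G$. The fibre coordinate of the lift is bounded, hence lies in $K$. This proves $(*)$.

The local derivations on $G$ form a torsor under the trivial bundle $T_G$. The rule $\varphi\mapsto\partial(\varphi(y))$ is a lift of $y$ to this torsor. It is bounded because $\partial$ preserves boundedness. By $(*)$, there is a derivation $\delta$ on $G$ for which $y$ is a solution.

Consider one factor of $P$, with local fibre coordinates $t_a=u_{ab}t_b$. The relations $c_a-c_b=\delta u_{ab}/u_{ab}$ define a $\mathbb G_a$-torsor over $G$. The values
$$c_a=\partial(t_a(p))/t_a(p)$$
give a lift of $y$ to it. This lift is bounded: on a thin set by (3.2), and elsewhere because $p$ is integral.

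By $(*)$, these values come from regular functions $c_a$ on the charts of $G$ satisfying the same relations. Put $\delta t_a=c_at_a$. Doing this for each factor extends $\delta$ to $Q=P\times_AG$. The point $q=(p,y)$ is an integral solution.

By Lemma 4.2, $y$ is generic. We identify $F=K(G)$ with the differential subfield $K(y)\subset M$.

**Step 2: $v(\varphi)\approx0$ on every thin set, for all $\varphi\in F^\times$.** After partitioning the thin set, we may assume that $y$ is bounded in an affine chart $U$ and that $\varphi\in\mathcal O(U)$. Let $J$ be the ideal generated by all the $\delta^j\varphi$. It is finitely generated, so (3.2) gives
$$0\lesssim v(\varphi)\lesssim\lambda_{V(J)}(y).$$
The closure of $V(J)$ is a proper invariant subset of $G$. By Lemma 4.2, it lies over a finite union of proper cosets $a_j+A_j$. Hence
$$\lambda_{V(J)}(y)\lesssim c\sum_j\lambda_0(x_j)$$
for some $c$, where $x_j$ is the image of $x-a_j$ in $A/A_j$. Each $x_j$ is generic, so Lemma 3.2 finishes this step.

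**Step 3: $G$ has no invariant prime divisor.** By Lemma 4.2, such a divisor would be the fibre over a point $e$ of an elliptic quotient $E$ of $A$. Take a non-constant regular function on $E\setminus\{e\}$. Its value at $y$ is bounded off a thin set by Lemma 4.1, and on that thin set by Step 2. So the value lies in $K$. This contradicts the genericity of $y$.

**Step 4: the torus directions.** Let $t=(t_1,\dots,t_r)$ be fibre coordinates over a dense open subset of $A$.

We first show that $t^n(p)\notin F$ for $0\ne n\in\mathbb Z^r$. Suppose $t^n(p)=g(y)$, and put $\theta=t^n/g\in K(Q)$. Then $\delta\theta/\theta$ lies in $K(G)$ and vanishes at $y$, so $\delta\theta=0$. The divisor of $\theta$ is pulled back from $G$, and its components are invariant. By Step 3, $\theta$ is a unit. Since $Q\to P$ is a bundle of affine spaces, $\theta$ is a non-constant unit on $P$ with $\theta(p)=1$. This contradicts nondegeneracy.

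Consequently the $t^n(p)$ are linearly independent over $F$. Otherwise, normalize a shortest relation as $1+\sum_{n\neq0}u_n=0$, with $u_n\in F^\times t^n(p)$. Differentiating gives a shorter relation, so every $u_n$ is constant. This contradicts the previous paragraph. Thus $q$ is generic in $Q$, and **$\alpha$ is dominant**.

Now let $s=\sum_{n\in I}s_nt^n$, with $I$ finite and nonempty and $s_n\in F^\times$. Put $u_n=s_nt^n(p)$. The Wronskian matrix $(\partial^ju_n/u_n)$ is invertible and has entries in $F$. So each $u_n$ is an $F$-linear combination of derivatives of $s(p)$. By Step 2 and (3.2), $v(u_n)\gtrsim v(s(p))$ on thin sets. Together with the triangle inequality, this gives
$$v(s(p))\approx\min_{n\in I}v(t^n(p))\quad\text{on every thin set.}\tag{5.1}$$

From now on, assume that $\alpha$ is generically finite.

**Step 5: $w$ is integral in the étale locus $W^\circ$ of $\alpha$.** Let $R'$ be a component of the divisor $W\setminus W^\circ$. Let $R\subset Q$ be the preimage of $\overline{\alpha(R')}$. If $R$ is invariant or has codimension $\ge2$, Lemma 4.1 shows that $w$ is integral in $W\setminus R'$.

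Otherwise, let $s$ be a local equation of the divisor $\overline{\alpha(R')}$. Then $Z=\{s=\delta s=0\}$ has codimension $\ge2$ in $Q$. Also, $\alpha^*s$ vanishes to order at least two along $R'$.

So at a place off a thin set where $\lambda_{R'}(w)>0$, the function $s(q)$ has a multiple zero. There $(\delta s)(q)$ vanishes too, so $\lambda_Z(q)>0$. By Lemma 4.1, these places form a thin set.

**Step 6: pluricanonical forms.** Let $\omega_A$ be an invariant volume form on $A$. Then
$$\omega=\omega_A\wedge d\log t_1\wedge\dots\wedge d\log t_r$$
is a well-defined, nowhere vanishing volume form on $P$. Let $\sigma$ be a logarithmic $m$-canonical form on $W$, and put $\varphi=\sigma/\alpha^*\omega^m$. This function is regular on $W^\circ$. So $\varphi(w)$ is bounded off a thin set $\Sigma$. We show that it is bounded on $\Sigma$ too.

For primitive $u\in\mathbb Z^r$, consider the divisorial valuation of $K(P)=K(A)(t)$ given by
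$$\mathrm{ord}_u\Big(\sum s_nt^n\Big)=\min_{s_n\ne0}\langle u,n\rangle.$$
The form $\omega$ has a simple pole along it. Along any extension of it to $K(W)$, the form $\alpha^*\omega$ still has a simple pole, while $\sigma$ has a pole of order at most $m$. So $\varphi$ has non-negative order at all these extensions.

Hence every coefficient of the minimal polynomial of $\varphi$ over $K(P)$ has $\mathrm{ord}_u\ge0$ for all $u$. Write a nonzero coefficient as $a/b$, with $a,b\in K(A)[t^{\pm1}]$. Then the Newton polytope of $a$ lies in that of $b$. By (5.1), $(a/b)(p)$ is bounded on $\Sigma$. By integral closedness, so is $\varphi(w)$.

Thus $\varphi(w)\in K$. Since $w$ is generic, $\varphi$ is constant. All logarithmic plurigenera of $W$ are therefore at most $1$. ∎

## 6. Solvable monodromy

The next statement is related to the nilpotency theorems of [CDY] and [CDHP].

**Proposition 6.1.** *Let $W$ be a smooth complex variety with a big representation $\rho$ whose image is virtually solvable. Suppose that every connected finite étale cover of $W$ has dominant quasi-Albanese map. Then some such cover has a generically finite morphism to a torus bundle.*

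*Proof.* After a cover, the Zariski closure of the image is a connected solvable group $U\rtimes T$, with $U$ unipotent and $T$ a torus.

*The group is $U\times T$.* Otherwise $T$ acts nontrivially on $U/[U,U]$, and the group surjects onto $\mathbb G_a\rtimes\mathbb G_m$. This gives a character $\theta$ of infinite order with $H^1(W,\mathbb C_\theta)\ne0$.

By (Q6), $\theta$ lies in a torsion translate of a positive-dimensional torus of characters with nonzero $H^1$. Pass to the cover killing the torsion character. Pull-back is injective on cohomology, so by (Q6) this cover dominates a curve with $\chi<0$. A further cover dominates a curve of genus $\ge2$. Its quasi-Albanese map is then not dominant, a contradiction.

*The torus bundle.* Let $\bar W$ be a smooth projective compactification with simple normal crossing boundary $\sum_{i\in I}D_i$. The Albanese map $a:\bar W\to A$ is surjective. Put
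$$\Lambda=\Big\{n\in\mathbb Z^I:\mathcal O\Big(\sum n_iD_i\Big)\in a^*\operatorname{Pic}A\Big\}.$$
A basis of $\Lambda$ gives line bundles on $A$, with trivializations of their pull-backs to $W$. These define a morphism $\alpha:W\to P$ to a torus bundle over $A$.

Let $j:Z\to W$ be a morphism from a smooth variety such that $\alpha j$ is constant. We will show that the map $j_*:\mathfrak m_Z\to\mathfrak m_W$ of rational Malcev Lie algebras is zero. Then $\pi_1(Z)$ has trivial image in $U$ and finite image in $T$. Since $\rho$ is big, it follows that $\alpha$ is generically finite.

*Vanishing of $j_*$.* Choose a normal crossing compactification $\bar Z$ to which $j$ extends. By (Q7) and strictness, it suffices to show that $j_*$ vanishes on the weight-graded Lie algebra. That algebra is generated by $H_1(\bar Z,\mathbb Q)$ in weight $-1$ and by the boundary loops in weight $-2$. The former maps to zero in $\mathrm{gr}_{-1}\mathfrak m_W=H_1(A,\mathbb Q)$, because $aj$ is constant.

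Let $\ell\ne0$ be a linear form on $\mathrm{gr}_{-2}\mathfrak m_W$. Divide $\mathfrak m_W$ by its part of weight $\le-3$ and by $\ker\ell$. After rescaling $\ell$, we obtain a lift of $\pi_1(W)\to\pi_1(A)$ to a central extension of $\pi_1(A)$ by $\mathbb Z$. A loop $\gamma_i$ around $D_i$ maps to the central element $n_i=\ell(\gamma_i)$.

This extension is the fundamental group of a circle bundle over $A$, with Euler class $\beta$. The bundle is aspherical, so its pull-back to $W$ has a section with winding number $n_i$ around $D_i$. Hence
$$a^*\beta=\pm\sum n_i[D_i].$$
As $a^*$ is an injective morphism of rational Hodge structures, $\beta$ has type $(1,1)$. Since $\operatorname{Pic}^0\bar W=a^*\operatorname{Pic}^0A$, we get $(n_i)\in\Lambda\otimes\mathbb Q$.

Because $\alpha j$ is constant, $j^*(\sum n_iD_i)=0$ as a divisor on $\bar Z$. So the loop around a boundary component $E$ of $\bar Z$ satisfies
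$$\ell(j_*\gamma_E)=\sum_i n_i\,\mathrm{ord}_E(j^*D_i)=0.$$
This holds for every $\ell$, so $j_*=0$. ∎

**Corollary 6.2.** *Let $W$ be a smooth geometrically irreducible $K$-variety of positive dimension with a generic integral point. View $W_{\bar K}$ as a complex variety through any isomorphism $\bar K\simeq\mathbb C$. If it has a big representation with virtually solvable image, then it is not of log general type.*

*Proof.* By §3.3 and Proposition 5.1, all its connected finite étale covers have dominant quasi-Albanese map. By Proposition 6.1, one such cover $W'$ has a generically finite morphism $\alpha$ to a torus bundle $P\to A$. Choose $\alpha$ with $\dim P$ minimal.

Then $\alpha$ is nondegenerate. Indeed, the restriction of $P$ to a proper coset is a smaller torus bundle. A non-constant unit on $P$ is a monomial in the fibre coordinates. So each component of one of its level sets is a smaller torus bundle, over a finite étale cover of $A$.

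Now §3.3 and Proposition 5.1 give $\bar\kappa(W)=\bar\kappa(W')\le0$. ∎

## 7. Proof of Theorem C

**Proposition 7.1.** *Let $\psi:X\to B$ be a morphism of smooth varieties. Suppose there is a countable union of proper closed subsets of $X$ with the following property. Every positive-dimensional closed subvariety contracted by $\psi$ and not contained in this union is of log general type, and its resolution has a big representation with virtually solvable image. Then conclusions (i) and (ii) of Theorem C hold.*

*Proof.* Choose a countable algebraically closed field $k\subset\mathbb C$ over which all the data are defined. Let $Z_1\subset Z_2\subset\cdots$ be proper closed $k$-subsets of $X$ such that every proper closed $k$-subset lies in one of them. Let $x_1,\dots,x_n\in k(X)$ be the affine coordinates of the embedding of $X$.

If (i) fails, choose $f_i:\mathbb D^*\to X$, with image not in $Z_i$, such that $f_i$ has an essential singularity and $\psi f_i$ has none. Identify $\mathbb D^*$ with $S_i=\{|z|>1/2\}$. Put $\tau_i(r)=\sum_jT(r,x_jf_i)$. Then $\tau_i(r)/\log r\to\infty$, and we are in the analytic setting.

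If (ii) fails, choose $f_i:C_i\to X$, with image not in $Z_i$, such that
$$\deg f_i>i\,(|\chi(C_i)|+1+\deg\psi f_i).$$
Let $S_i$ be the completion of $C_i$, and put $\tau_i=\sum_j\deg(x_jf_i)\ge\deg f_i$. Take $\partial$ dual to a nonzero holomorphic form if $S_i$ has positive genus, and $\partial=d/dz$ on $\mathbb P^1$. Then (3.1) holds, and the punctures form a thin set.

In both cases $\sum_jh(x_j(f))=1$, where $f=(f_i)$. Thus $f$ is an integral point of $X(M)$ that is not in $X(K)$. It lies in no proper closed $k$-subset, and $\psi(f)\in B(K)$.

Let $W\subset X_K$ be its $K$-closure. Since $K$ is algebraically closed in $M$, the variety $W$ is geometrically irreducible and of positive dimension. A resolution of $W$ has a generic integral point.

The field $\bar K$ has the cardinality of the continuum, so there is a $k$-isomorphism $\bar K\simeq\mathbb C$. It turns $W$ into a complex subvariety of $X$ that is contracted by $\psi$ and lies in no proper closed $k$-subset. The hypothesis now contradicts Corollary 6.2. ∎

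Conclusions (i) and (ii) descend from any model of $X$. Indeed, maps whose image is not in the exceptional locus lift after an étale cover of the source of bounded degree. We also use that composing with a fixed morphism multiplies degrees by at most a constant.

**The second case of Theorem C.** The generically finite map from the geometric generic fibre to a semi-abelian variety spreads out after a generically finite base change. So subvarieties of fibres through a very general point have maximal quasi-Albanese dimension. They therefore carry a big abelian representation. They are of log general type by (Q8), and Proposition 7.1 applies.

For the first case we need one more result. Its ramification estimate follows an idea of Yamanoi [Y1].

**Proposition 7.2.** *Let $Y$ be smooth, with a big Zariski dense representation into an almost simple group. Then there is $c$ such that $\deg f\le c(|\chi(C)|+1)$ for all $f:C\to Y$ with image not in a fixed proper closed subset.*

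*Proof.* Apply (Q2). In case (a), we may assume that the local monodromies are unipotent. The Griffiths line bundle on $\bar Y$ is then big [Gr]. Its degree on the completion of $C$ is at most $c(|\chi(C)|+1)$ by the Arakelov inequality [JZ]. Writing a multiple of it as ample plus effective proves the claim.

In case (b), let $\hat Y$ be a resolution of $\nu^{-1}(Y)$, and put $d=\deg\nu$. By (Q1), $\hat Y$ is of log general type. So the case of Theorem C already proved applies to it.

Excluding a proper closed subset, $f$ lifts to $f':C'\to\hat Y$, where $C'\to C$ is finite of degree $\le d$. This cover ramifies only at points mapping to a zero of some $\eta$. Let $n_\eta$ be the number of these points. By Riemann–Hurwitz,
$$\deg f'\le c_1\Big(|\chi(C)|+1+\sum_\eta n_\eta\Big).\tag{7.1}$$

If $f'^*\eta\neq0$, it is a nonzero section of the pull-back of the log canonical bundle of $C$. It vanishes at the points counted by $n_\eta$, so $n_\eta\le d|\chi(C)|$.

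Suppose $f'^*\eta=0$. As a logarithmic form on $\hat Y$, $\eta$ comes from an invariant form on the quasi-Albanese variety. Divide by the largest semi-abelian subvariety on which that form vanishes. Let $\Phi$ be the resulting map from $\hat Y$, and let $V$ be the closure of its image. Then $e=\dim V\ge1$.

The form $\eta$ restricts to zero on each component of the preimage of its zero locus. By functoriality of the quasi-Albanese map, $\Phi$ sends this preimage to a finite set.

Let $b$ be a point of this set. Let $u$ be the local primitive of the invariant form with $u(b)=0$. It is nonzero on each branch of $V$ at $b$. So $\mathcal O^{an}_{V,b}/(u,\mathfrak m_b^l)$ has length $O(l^{e-1})$. For any integer $\ell\ge1$ and large $m$, there is therefore a form $F$ of degree $m$, nonzero on $V$, whose germ lies in $(u)+\mathfrak m_b^{\ell m}$. This form does not depend on $f$.

Near any point of $C'$ over $b$, we have $u\circ\Phi f'=0$. So $F\circ\Phi f'$ vanishes there to order $\ge\ell m$. Unless $\Phi f'(C')\subset\{F=0\}$, there are at most $\deg(\Phi f')/\ell$ such points.

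Thus, excluding a proper closed subset that depends on $\ell$,
$$n_\eta\le d|\chi(C)|+\frac{c_2}{\ell}\deg f',$$
with $c_2$ independent of $\ell$. Take $\ell$ large and substitute in (7.1). ∎

**The first case of Theorem C.** Passing to a model, assume that the algebraic monodromy group $\mathbf G$ is connected. Let $\mathbf G_1,\dots,\mathbf G_s$ be its adjoint simple quotients. The kernel of $\mathbf G\to\prod\mathbf G_j$ is solvable.

By (Q1), on a further model, the representation into each $\mathbf G_j$ is pulled back along a dominant morphism $\psi_j:X\to Y_j$ from a big Zariski dense representation. Put
$$\Psi=(\psi,\psi_1,\dots,\psi_s):X\to B\times\prod_j Y_j.$$
The monodromy on a subvariety contracted by $\Psi$ is solvable. If the subvariety passes through a very general point, the restricted representation is big, and the subvariety is of log general type by (Q8). So Proposition 7.1 applies to $\Psi$.

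Add to $Z$ the preimages of the exceptional sets of the $Y_j$. By (Q1), the maps $\psi_jf$ then have no essential singularity. By Proposition 7.2, $\deg\psi_jf\le c(|\chi(C)|+1)$. Hence (i) and (ii) for $\Psi$ imply (i) and (ii) for $\psi$. ∎

## 8. Proofs of Theorems A and B

Recall that
$$\mathrm{Sp}_{sab}\subset\mathrm{Sp}_h\subset\mathrm{Sp}_p.\tag{8.1}$$
For the first inclusion, almost every translate of a one-parameter subgroup misses a given subset of codimension $\geq 2$. For the second, compose an entire curve with $e^{1/z}$.

**Proposition 8.1.** *If a smooth $X$ has a big representation and is not of log general type, then $\mathrm{Sp}_{sab}(X)=X$.*

*Proof.* We use induction on $\dim X$, and we may pass to models. By induction, we are done in the following situation:

$(\dagger)$ *A model has a non-constant morphism whose very general fibre has a positive-dimensional component that is not of log general type.*

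By (Q5), $(\dagger)$ holds if a model dominates a positive-dimensional variety of log general type. Assume that no model does.

Then the monodromy is virtually solvable by (Q1). Also, every connected finite étale cover has dominant quasi-Albanese map, because a subvariety of a semi-abelian variety is of log general type modulo its stabilizer. By Proposition 6.1, we may assume that $X$ has a generically finite morphism to a torus bundle $P\to A$.

Compactify $P$ as a $(\mathbb P^1)^r$-bundle. Its logarithmic cotangent bundle is an extension of trivial bundles. So, on a suitable compactification $(\bar X,D)$, a successive extension of trivial line bundles maps nontrivially to $\mathcal O(K_{\bar X}+D)$. Hence $\bar\kappa(X)\ge0$.

If $\bar\kappa(X)>0$, the logarithmic Iitaka fibration gives $(\dagger)$.

Suppose $\bar\kappa(X)=0$. If $X\to A$ is constant or generically finite, then $X$ has maximal quasi-Albanese dimension, and (Q3) applies. Otherwise (Q5) gives $(\dagger)$, since subvarieties of $A$ have non-negative Kodaira dimension. ∎

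**Proof of Theorem A.** Assume (1). Theorem C, with $B$ a point, gives (5). Then (8.1) gives (3) and (4). Non-constant images of curves with $\chi\ge0$ lie in $\mathrm{Sp}_h(X)$, so Theorem C(ii) gives (6).

Let $Z_0$ be the proper closed subset from (Q4). A subvariety $V\not\subset Z_0$ has a big representation on its resolution. If $V$ is not of log general type, Proposition 8.1 gives $V\subset\mathrm{Sp}_h(X)$. Thus $\mathrm{Sp}_{alg}(X)\subset Z_0\cup\mathrm{Sp}_h(X)$, which proves (2).

Now assume that (1) fails. Then (2) fails by definition, and (3), (4), (5) fail by Proposition 8.1 and (8.1). To disprove (6), let $Z\subsetneq X$ be closed. Choose a non-constant $A^\circ\to X$, as in the definition of $\mathrm{Sp}_{sab}$, with image not in $Z$.

If this map is non-constant on a general translate of some $\mathbb G_m\subset A$, that translate is a curve with $\chi=0$ violating the inequality.

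Otherwise the map descends to the abelian quotient, so we may assume that $A$ is abelian. Take a smooth complete intersection curve $C\subset A$. For general $a$, the map $x\mapsto a+nx$ sends $C$ into $A^\circ$, and the image in $X$ is not contained in $Z$. Its degree in $X$ is a fixed positive multiple of $n^2$, while $\chi(C)$ is fixed. So (6) fails. ∎

**Proof of Theorem B.** The local system is big on a resolution $\tilde V$ of every closed subvariety $V\subset X$. So Theorem A applies to each $\tilde V$. The objects defining each special set lift and descend along $\tilde V\to V$, unless they lie in the exceptional locus.

Let $\bullet$ denote any of the four types. If $V$ is positive-dimensional and not of log general type, then $\mathrm{Sp}_\bullet(\tilde V)=\tilde V$. Hence $\mathrm{Sp}_{alg}(X)\subset\mathrm{Sp}_\bullet(X)$.

Conversely, let $V$ be a component of $\mathrm{Sp}_\bullet(X)$. The objects of type $\bullet$ contained in $V$ are dense in it, so $\mathrm{Sp}_\bullet(\tilde V)=\tilde V$. Thus $V$ is not of log general type, and $V\subset\mathrm{Sp}_{alg}(X)$. This proves the equality of the four sets and the last assertion.

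Finally, we prove by Noetherian induction on $V$ that the degree inequality holds for curves in $V$ not contained in $\mathrm{Sp}(X)$. If $V$ is a point or is not of log general type, there are no such curves. Otherwise, Theorem A(6) for $\tilde V$ handles the curves not contained in a proper closed subset of $V$, and the induction hypothesis handles the rest. ∎
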